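\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\sx}{\mathscr X}
\newcommand{\sy}{\mathscr Y}
\newcommand{\su}{\mathscr U}
\newcommand{\sv}{\mathscr V}
\newcommand{\sw}{\mathscr W}
\newcommand{\scc}{\mathscr C}
\newcommand{\se}{\mathscr E}
\newcommand{\sh}{\mathscr H}
\newcommand{\sq}{\mathscr Q}
\newcommand{\sbb}{\mathscr B}
\newcommand{\sg}{\mathscr G}
\newcommand{\sn}{\mathscr N}
\newcommand{\so}{\mathscr O}
\newcommand{\wt}{\widetilde}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
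\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[On degenerations of rationally connected varieties]{On degenerations of rationally connected varieties in residue characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every degeneration of a smooth projective separably rationally connected variety, over an arbitrary residue field of characteristic $p$, contains a geometrically irreducible subvariety. The base may be any discrete valuation ring of equal characteristic, or one of mixed characteristic having a uniformizer algebraic over $\Q_p$. The proof rests on an acyclicity theorem for Galois fixed loci in Berkovich spaces and does not use resolution of singularities.
\end{abstract}

\setcounter{tocdepth}{2}
\maketitle
\tableofcontents

\section{Introduction}
Let $R$ be a discrete valuation ring whose residue field $k$ has characteristic $p>0$. Let $\sx$ be a proper $R$-scheme whose generic fiber is smooth, projective and separably rationally connected. The special fiber $\sx_k$ can be very singular, and the Galois group of $k$ may fix none of its geometric components. Koll\'ar \cite{Ko2} asked whether a degeneration of a rationally connected variety must nevertheless contain a geometrically irreducible subvariety defined over $k$.

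In residue characteristic $0$ the answer is yes, by Koll\'ar \cite{Ko2} for Fano varieties and by Hogadi--Xu \cite{HX} in general. These proofs use resolution of singularities and Kawamata--Viehweg vanishing. In residue characteristic $p$ the question was treated for finite $k$ by Esnault--Xu \cite{EX}, and for $k$ containing $\overline{\F}_p$ by Starr \cite{St}. For complete intersections it goes back to a conjecture of Ax \cite{Ax}; see \cite{DJL}, \cite{Wi} for partial results in characteristic $p$.

Our purpose here is to remove all assumptions on $k$.

\subsection{Main results}
Consider the following condition on $R$:
\begin{itemize}
\item[(H)] the completion of $R$ contains the ring of integers $\so_E$ of a local field $E$, and a uniformizer of $E$ is a uniformizer of this completion.
\end{itemize}
It always holds in equal characteristic, with $E=\F_p((t))$. In mixed characteristic it asks for a uniformizer algebraic over $\Q_p$, so it holds for Cohen rings and for rings of Witt vectors of perfect fields.

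\begin{theorem}\label{main}
Assume that $R$ satisfies {\rm (H)}. Let $\sx$ be a proper $R$-scheme with smooth, projective, separably rationally connected generic fiber. Then $\sx_k$ contains a geometrically irreducible closed $k$-subvariety. In particular, $\sx(k)\neq\emptyset$ if $k$ is perfect and pseudo algebraically closed.
\end{theorem}

Section \ref{appl} contains a version over regular bases of any dimension, as well as the application to Ax's conjecture.

We deduce Theorem \ref{main} from a topological statement. Let $K_0$ be a complete valued field with residue characteristic $p$ and value group $\R_{>0}$. Let $F$ be its algebraic closure, and equip $F(x)$ with the Gauss norm. If $X$ is a variety over $F(x)$, we call a point $v$ of the Berkovich space $X^{\an}$ {\em primary} if $\wt F(x)$ is separably closed in the residue field of $\sh(v)$. The primary points form a closed subset $X^{\pr}\subset X^{\an}$.

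\begin{theorem}\label{acyclic}
If $X$ is a smooth projective separably rationally connected variety over $F(x)$, then $H^0(X^{\pr},\Q)=\Q$ and $H^i(X^{\pr},\Q)=0$ for $i>0$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The space $X^{\pr}$ is a Galois fixed locus. Theorem \ref{acyclic} is thus an equivariant, rational counterpart of the contractibility theorems of de Fernex--Koll\'ar--Xu \cite{dFKX} and Brown--Foster \cite{BF}, which are proved in residue characteristic $0$ by the minimal model program.
\item We do not know how to remove (H) in mixed characteristic. Nor do we show that the subvariety can be chosen rationally connected, as it can in characteristic $0$ \cite{HX}.
\end{enumerate}
\end{remark}

\subsection{Proof of Theorem \ref{main}}
We outline the argument. Approximation, Weil restriction and restriction to a generic line (compare \cite{DJL}, \cite{St}) lead to a variety $X$ over $K_0(x)$. The Galois group of $\wt F(x)$ then accounts for all of the Galois group of $k$ except the Frobenius of $\overline{\F}_p$. So we need a primary point fixed by a single automorphism. Theorem \ref{acyclic} and the Lefschetz fixed point formula provide one.

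To prove Theorem \ref{acyclic}, we use a Galois alteration by a tower of semistable curves to replace the pair $(X^{\an},X^{\pr})$ by a pair of finite complexes $(\Sigma,Y)$. It is easy to see that $\Sigma$ is acyclic. The point is to extend cohomology classes from $Y$ to $\Sigma$, and this takes three steps. First, we realize all points of $\Sigma$ as Gauss points of a single curve $C\to\PP^1$ on which $X$ has a section; only the absolute value of the field of constants varies. Next, we deform the section so that the map $C\to\PP^1$ moves in a large projective space. This is where we use the theorem of Graber--Harris--Starr and de Jong--Starr. The deformed curves give points of the relevant fixed locus, except over a subset of large codimension in the reduction of the projective space. Finally, a Lefschetz hyperplane theorem for Berkovich spaces shows that this subset does not affect cohomology in low degrees.

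\subsubsection{Notation and conventions.}
We abbreviate ``smooth, projective and separably rationally connected'' to SRC. A {\em valued field} $K$ carries a nontrivial real non-archimedean absolute value and need not be complete. We write $\so_K$, $\wt K$, $K^h$ for its valuation ring, residue field and henselization. Analytifications are taken over the completion. The absolute Galois group of a field $\kappa$ is denoted by $\sg_\kappa$.

Cohomology of topological spaces is sheaf cohomology with coefficients in $\Q$. For compact Hausdorff spaces it satisfies proper base change and turns cofiltered limits into colimits. If a profinite group $G$ acts on a compact pair $(Z,Z_0)$, then
\begin{equation}\label{transfer}
H^*(Z/G,Z_0/G)\to H^*(Z,Z_0)\quad\text{is injective.}
\end{equation}
A {\em compact family of absolute values} on a field $L$ is a compact Hausdorff space $Z$ with absolute values $|\cdot|_z$, $z\in Z$, such that $z\mapsto |f|_z$ is continuous for all $f\in L$. Their extensions to a normal algebraic extension $L'/L$ form a compact family whose quotient by $\Aut(L'/L)$ is $Z$.

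We use the following facts about SRC varieties.
\begin{enumerate}
\item[(S1)] Being SRC is an open condition in smooth projective families. Over an algebraically closed field, any finite set of points of an SRC variety lies on a very free rational curve \cite{KMM}, \cite[IV.3]{Ko1}.
\item[(S2)] A proper morphism to a smooth projective curve over an algebraically closed field, with SRC generic fiber, has a section \cite{GHS}, \cite{dJS}. It has one through any given point of an SRC fiber \cite[IV.6.10]{Ko1}.
\end{enumerate}

\section{Skeleta and primary points}
In this section we replace $X^{\an}$ and $X^{\pr}$ by finite complexes.

\subsection{Two lemmas}
Let $X$ be a variety over a valued field $K$ and let $\kappa'/\wt K$ be a Galois extension. Set
$$X^{\kappa'}:=\{v\in X^{\an}:\ \wt{\sh(v)}\otimes_{\wt K}\kappa'\text{ is a field}\}.$$
If $K'$ is the unramified extension of the completion of $K$ with residue field $\kappa'$, then $X^{\kappa'}$ is the homeomorphic image of the fixed locus of $\Gal(\kappa'/\wt K)$ in $X_{K'}^{\an}$. In particular it is closed. For $\kappa'=\wt K$ we get $X^{\an}$, and for the separable closure we get $X^{\pr}$.

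\begin{lemma}\label{open}
If $X$ is smooth and $U\subset X$ is a dense open subset, then $H^*(X^{\kappa'})\simeq H^*(U^{\kappa'})$.
\end{lemma}
\begin{proof}
It suffices to show that $Rj_*\Q=\Q$ for the inclusion $j$. So we may assume that $X$ is affine, with \'etale coordinates and Hasse derivatives $\partial^\alpha$. Each point has a basis of compact neighborhoods $N$ defined by finitely many inequalities $a\le|f|\le b$, with $b>0$. Fix such an $N$. For $\rho\ge0$ small, the formula
$$|f(v_\rho)|=\max_\alpha|\partial^\alpha f(v)|\rho^{|\alpha|}$$
defines a homotopy of $N$ into itself, with $v_0=v$ and $v_\rho\in U^{\an}$ for $\rho>0$. Taylor expansion embeds $\sh(v_\rho)$ in the completion of a rational function field over $\sh(v)$ with a monomial norm. The residue field of the latter is purely transcendental over $\wt{\sh(v)}$. Hence the homotopy preserves $X^{\kappa'}$, and $N\cap U^{\kappa'}\to N\cap X^{\kappa'}$ is a homotopy equivalence.
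\end{proof}

\begin{lemma}\label{tensor}
Let $M$ be a rational function field, with a monomial norm, over an algebraically closed valued field with value group $\R_{>0}$. Let $M'$ and $L$ be valued extensions of $M$, with $M'$ algebraic. Assume that $\wt L\otimes_{\wt M}\wt{M'}$ is a field. Then there is a unique multiplicative seminorm on $L\otimes_MM'$ extending the two absolute values, and its residue field is $\wt L\otimes_{\wt M}\wt{M'}$.
\end{lemma}
\begin{proof}
We may assume that $M'/M$ is finite. The field $M$ is defectless by the stability theorem \cite{Ku}, so $[M'^h:M^h]=[\wt{M'}:\wt M]=:n$. The algebra $L^h\otimes_{M^h}M'^h$ has degree $n$ over $L^h$, and each of its quotient fields has residue degree at least $n$. It is therefore a field, with the stated residue field.
\end{proof}

\subsection{Skeleta}
We quote results of de Jong \cite{dJ2} and Berkovich.

\begin{theorem}{\rm (\cite[Lemma 9.2 and \S8]{Be2})}\label{berk}
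Let $X$ be a geometrically integral projective variety of dimension $d$ over a henselian valued field $K$.
\begin{enumerate}
\item There are a finite extension $K'/K$, a tower $\sx_d\to\cdots\to\sx_0=\Spec\so_{K'}$ of projective nodal curves with smooth geometrically connected generic fibers, a finite group $\Gamma$ acting on the tower over $\so_K$, and a $\Gamma$-invariant alteration $X':=\sx_d\otimes K'\to X$, such that $K(X')^\Gamma$ is purely inseparable over $K(X)$.
\item The space $X'^{\an}$ has a strong deformation retraction onto a skeleton $\Sigma'$. The skeleton consists of absolute values on $K(X')$ and is the realization of a finite polysimplicial set attached to the special fiber. The retraction preserves dense Zariski open subsets. These constructions commute with isomorphisms of towers and with extension of the valued ground field.
\end{enumerate}
\end{theorem}

We will need the local description of $\Sigma'$. The tower is covered by finitely many \'etale charts $\su_d\to\cdots\to\su_0$ in which $\su_i$ is \'etale over $\su_{i-1}[T_i,T_i']/(T_iT_i'-a_i)$. Every point of $\Sigma'$ lifts to a point $w$, centered on one of the charts, whose restriction to $K'(T_1,\dots,T_d)$ is monomial. The field $\sh(w)$ is unramified over the completion of $K'(T_1,\dots,T_d)$.

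From now on $K_0$ and $F$ are as in the introduction, and $\kappa:=\wt F(x)$. Let $X$ be a smooth projective geometrically connected variety over $F(x)$. After a finite extension of $K_0$ we may fix a model of $X$ over $K_0(x)$, so that $\Aut(F/K_0)$ acts on $X^{\an}$. We apply Theorem \ref{berk} over $K_0(x)^h$. Extending scalars to $F(x)^h$ and choosing a component, we get data of the same kind over $F(x)^h$. Let $\Sigma\subset X^{\an}$ be the image of the skeleton, and set $Y:=\Sigma\cap X^{\pr}$.

\begin{proposition}\label{skeleton}
\begin{enumerate}
\item $Y$ is a finite simplicial complex, stable under $\Aut(F/K_0)$.
\item There is a finite Galois extension $\kappa'/\kappa$ such that $Y=\Sigma\cap X^{\kappa'}$.
\item Restriction gives $H^*(X^{\an})\simeq H^*(\Sigma)$ and $H^*(X^{\kappa'})\simeq H^*(X^{\pr})\simeq H^*(Y)$.
\item If $X$ is SRC, then $\Sigma$ has the cohomology of a point and $Y\ne\emptyset$.
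\end{enumerate}
\end{proposition}
\begin{proof}
Let $U$ be a dense open subset over which $X'/\Gamma\to X$ is a finite universal homeomorphism. Over an algebraic closure of $F(x)^h$, the retraction descends to a deformation retraction of the analytification of $U$ onto a finite complex $\overline\Sigma$. It is equivariant for the Galois group of $K_0(x)^h$. After subdivision this group acts simplicially on $\overline\Sigma$, through a finite quotient.

Let $\sn$ be the Galois group of $F(x)^h$. Then $\Sigma=\overline\Sigma/\sn$, and $Y$ is the image of the points whose stabilizer in $\sn$ surjects onto $\sg_\kappa$. This gives (1). For (2), take for $\kappa'$ the field fixed by the kernel of the action of $\sn$ on $\overline\Sigma$. An equivariant retraction preserves fixed loci, so (3) follows from Lemma \ref{open}.

For (4), let $\sigma\in X(F(x))$, which exists by (S2). It is a primary point, so $Y\neq\emptyset$ by (3). Let $\Omega$ be an algebraic closure of the function field of $X$, and let $\Sigma_\Omega$ be the family of extensions to $\Omega$ of the points of $\Sigma$. By (S1) there is a map $\PP^1_\Omega\to X$ sending $0$ to the generic point and $\infty$ to $\sigma$. The Gauss points of radius $\rho\in[0,\infty]$ give a homotopy between $\Sigma_\Omega\to X^{\an}$ and a constant map. We conclude by (3) and (\ref{transfer}).
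\end{proof}

\section{A curve through the skeleton}
We show here that all points of $\Sigma$ are Gauss points of one curve, in a way that respects the primary locus.

\begin{proposition}\label{curve}
There are an algebraically closed field $F_1\supset F$, a smooth projective connected curve $C$ over $F_1$, an $F$-embedding of the function field of $X$ into $F_1(C)$, and a compact family $Z$ of absolute values on $F_1(C)$, with the following properties. Let $\gamma\in X(F_1(C))$ be the point given by the embedding.
\begin{enumerate}
\item Each $z\in Z$ extends the absolute value of $F$, and its restriction to $F_1(x)$ is the Gauss norm over $(F_1,|\cdot|_z)$.
\item The point $\gamma$ induces a map $Z\to\Sigma$, which is the quotient by a profinite group.
\item If $\gamma(z)\in Y$, then $\kappa$ is separably closed in the residue field $\kappa_z$ of $z$.
\end{enumerate}
\end{proposition}

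\begin{proof}
We use the data of Theorem \ref{berk} over $F(x)^h$. Let $L'$ be the function field of $X'$; we may assume that $\Gamma$ acts faithfully on it. Since $|F^\times|=\R_{>0}$, a nonzero element $f$ of a valued extension of $F$ has a {\em normalized reduction} $\wt f$, namely the residue of $f/c$ for some $c\in F$ with $|c|=|f|$. It is well defined up to $\wt F^\times$.

\smallskip
(i) {\em Removing inertia.} Let $V=(V_g)_{g\in\Gamma}$ be variables permuted by $\Gamma$, and set $L:=L'(V)^\Gamma$. Extend each $w\in\Sigma'$ to $L'(V)$ by the Gauss norm and restrict to $L$. This makes $\Sigma=\Sigma'/\Gamma$ a compact family of absolute values on $L$. Write $\wt L_v$ for the residue field at $v\in\Sigma$.

The stabilizer of $w$ in $\Gamma$ is also the stabilizer of its Gauss extension, and $\sg_{L'(V)^h}\to\sg_{L'^h}$ is surjective. Hence $\sg_{L^h}\to\sg_{(L'^\Gamma)^h}$ is surjective. In particular, $\kappa$ is separably closed in $\wt L_v$ if $v\in Y$.

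\smallskip
(ii) {\em Separating functions.} We claim that there is a finite set $\Phi\subset L^\times$, containing $x$, such that $\wt L_v$ is finite and separable over $\wt F(\wt\Phi)$ for every $v\in\Sigma$.

Take the charts $\su_d\to\sx_d$ to be connected and standard \'etale over affine open subsets. For one chart, let $L''=L'(\theta)$ be its function field, where $\theta$ is the standard generator. Choose $T_0\in K'$ whose reduction is a separating element of $\wt{K'}/\wt F$. Consider the polynomial
$$\mathbf N:={\rm Norm}_{L''(V)/L}\Big(S-S'V_1-S''\theta-\sum_{i=0}^dS_iT_i\Big)\in L[S,S',S'',S_0,\dots,S_d].$$
Let $\Phi$ consist of $x$, the nonzero coefficients of $\prod_g(S-V_g)$, and the nonzero coefficients of $\mathbf N$ for all charts.

Given $v$, choose a chart and a point $w$ over $v$ as in the local description of $\Sigma'$. Extend the Gauss extension of $w$ to a Galois closure of $L''(V)/L$. Rescale $S_i$ by an element of $F$ so that its coefficient in the displayed linear form is a unit. By Gauss's lemma, the normalized reduction of $\mathbf N$ is the product of the normalized reductions of its linear factors. Its coefficients lie in $\wt F(\wt\Phi)$.

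The reduction of the displayed factor occurs only once in this product. Indeed, a conjugate factor with proportional reduction comes from an embedding that fixes the residues of $V_1$ and $\theta$. The first condition forces it to fix $L'(V)$, and then the second forces it to fix $\theta$, since the chart is \'etale. A simple linear factor, monic in $S$, is defined over the separable closure of the field of coefficients. So the $\wt T_i$ are separable algebraic over $\wt F(\wt\Phi)$, and so are the $\wt V_g$. The residue field of $L''(V)$ is finite and separable over $\wt F(\wt T_0,\dots,\wt T_d,\wt V)$, and it contains $\wt L_v$. This proves the claim. It also shows that $\wt L_v/\wt F$ and $L/F$ have the same transcendence degree, which we denote by $n+1$.

\smallskip
(iii) {\em Generic linear sections.} Introduce variables $u_{i,f}$, for $1\le i\le n$ and $f\in\Phi$, and set
$$\psi_i:=\sum_{f\in\Phi}u_{i,f}f,\qquad M:=F(u,\psi_1,\dots,\psi_n)\subset L(u).$$
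Extend $v$ to the monomial norm on $L(u)$ with $|u_{i,f}|=|f|_v^{-1}$. It depends continuously on $v$, and its residue field is $\wt L_v(\wt u)$. With compatible normalizations, $\wt\psi_i=\sum_f\wt u_{i,f}\wt f$.

By (ii), $\wt\Phi$ defines a generically unramified map from a model of $\wt L_v$ to an affine space. So the $\wt\psi_i$ are algebraically independent over $\wt F(\wt u)$, the norm on $M$ is monomial, and $\wt L_v(\wt u)/\wt M$ is the function field of the intersection of this model with $n$ generic affine hyperplanes. By Bertini's theorem \cite[Th.~6.3]{Jo}, the extension $\wt L_v(\wt u)/\wt M$ is regular. The function $\wt x$ is transcendental over $\wt M$, because the generic curve section passes through two independent generic points.

Let $F_1$ be the algebraic closure of $M$, and let $Z$ be the family of all extensions of the above norms to the compositum $L(u)F_1$. Let $F_1(C)$ be the subfield generated by $F_1$ and the function field of $X$. Properties (1) and (2) are now clear. By Lemma \ref{tensor}, the residue field of $L(u)F_1$ is $\wt L_v(\wt u)\otimes_{\wt M}\wt F_1$. If $v\in Y$ and $\kappa''/\kappa$ is finite and separable, then $\wt L_v\otimes_\kappa\kappa''$ is a field by (i). Bertini's theorem, applied to this field, shows that $(\wt L_v\otimes_\kappa\kappa'')(\wt u)\otimes_{\wt M}\wt F_1$ is a field. This gives (3).
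\end{proof}

\section{A Lefschetz theorem for Berkovich spaces}
The goal of this section is to transfer a hyperplane theorem from \'etale cohomology to the cohomology of Berkovich spaces. We use weights, in the spirit of \cite{Be3} and \cite{Pa}. Fix a prime $\ell\neq p$.

\subsection{Two known results}
\begin{theorem}{\rm (Deligne, \cite[Cor.~3.4.1]{Ka})}\label{deligne}
Let $S$ be a smooth connected quasi-projective variety of dimension $r$ over an algebraically closed field, and let $f:S\to\A^r$ be quasi-finite. For a general affine hyperplane $\Lambda$, the map $H^j(S,\Q_\ell)\to H^j(f^{-1}\Lambda,\Q_\ell)$ is bijective for $j\le r-2$.
\end{theorem}

\begin{theorem}{\rm (Vezzani, \cite{Ve})}\label{vezzani}
Let $S$ be a smooth quasi-compact rigid variety over a local field, and let $\overline S$ be its base change to a completed algebraic closure. The cohomology of the Berkovich space of $\overline S$ with coefficients in $\Q_\ell$ is functorially isomorphic to the largest subrepresentation of $H^*_{\text{\rm\'et}}(\overline S,\Q_\ell)$ on which a lift of Frobenius acts by roots of unity.
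\end{theorem}

\subsection{Generic hyperplane sections}
\begin{proposition}\label{lefschetz}
Let $F_2$ be an algebraically closed field containing a local field $E$ of residue characteristic $p$. Let $Q$ be a smooth projective connected $F_2$-variety of dimension $r$, and let $f:Q\to\PP^r$ be surjective. Let $F'$ be an algebraic closure of $F_2(s_0,\dots,s_r)$, and let $\Lambda\subset\PP^r_{F'}$ be the hyperplane with coefficients $s_0,\dots,s_r$. Then, for every absolute value on $F'$ extending that of $E$,
$$H^j\big(Q_{F'}^{\an},(f^{-1}\Lambda)^{\an}\big)=0,\qquad j\le r-2.$$
\end{proposition}

\begin{proof}
We replace $E$ by a finite extension whenever necessary. \'Etale cohomology will be geometric, with coefficients in $\Q_\ell$. We use that direct images of constructible sheaves commute with analytification \cite[\S7.5]{Be1}.

\smallskip
(i) {\em Weights.} The Frobenius weights on the \'etale cohomology of a smooth quasi-compact separated rigid variety over $E$ are $\geq0$. Indeed, by \cite[Th.~1.4]{Ha} such a variety has an \'etale hypercovering by generic fibers of semistable formal schemes. For these the claim follows from the description of nearby cycles by the sheaves $\Q_\ell(-a)$, $a\ge0$, on the strata.

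Let $B$ be an $E$-variety and let $V\subset B^{\an}$ be a strictly affinoid domain. For $S\to B$, with $S$ smooth over $E$, let $S_V\subset S^{\an}$ be the preimage of $V$. Then $H^*_{\text{\'et}}(S_V)$ also has weights $\geq0$. By alterations \cite{dJ1} and the trace map, it is enough to see this when $S$ is the complement of a strict normal crossings divisor in a smooth variety proper over $B$, and then we apply the Gysin spectral sequence.

If $S^\circ\subset S$ is open and dense, we stratify its complement by smooth varieties. By purity, cohomology with supports in the complement has weights $\geq2$. Hence
\begin{equation}\label{w0}
W_0H^j_{\text{\'et}}(S_V)\simeq W_0H^j_{\text{\'et}}(S^\circ_V),
\end{equation}
where $W_0$ denotes the part of weight $0$. It is a subrepresentation, since there are no negative weights.

\smallskip
(ii) {\em Spreading out.} Choose a dense open subset $Q^\circ\subset Q$ that is quasi-finite over $\A^r\subset\PP^r$. The separable closure of $F_2(s)$ is a filtered union of algebras $A$ that are \'etale over $A_0[s]$, where $A_0\subset F_2$ is smooth over $\overline E$. For $A$ large and $B=\Spec A$, the varieties $Q$ and $f^{-1}\Lambda$ spread out to projective $B$-schemes $\sy$ and $\sy'$. Both are smooth over $\overline E$, because the incidence variety in $Q\times\A^{r+1}$ is a vector bundle over $Q$. Let $\sy^\circ$ and $\sy'^\circ$ be the open subsets defined by $Q^\circ$.

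By Theorem \ref{deligne} and constructibility, for $A$ large the higher direct images of $\Q_\ell$ from $\sy^\circ$ and $\sy'^\circ$ to $B$ agree in degrees $\le r-2$, and so do their truncations $\tau_{\le r-2}$. Therefore $H^j_{\text{\'et}}(\sy^\circ_V)\simeq H^j_{\text{\'et}}(\sy'^\circ_V)$ for all $V$ and $j\le r-2$. By (\ref{w0}) and Theorem \ref{vezzani}, the geometric Berkovich spaces of $\sy_V$ and $\sy'_V$ have the same cohomology in these degrees.

\smallskip
(iii) {\em Passage to the limit.} The absolute value of $F'$ defines a point of each $B^{\an}$. Let $V$ run through the neighborhoods of this point, and let $A$ grow. The limits of the compact spaces $\sy_V$ and $\sy'_V$ are $Q_{F'}^{\an}$ and $(f^{-1}\Lambda)^{\an}$, since purely inseparable extensions do not change Berkovich spaces. So restriction is bijective in degrees $\le r-2$, and the proposition follows.
\end{proof}

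\section{Deformations of sections}
In this section we deform a section defined on a curve $C\to\PP^1$, while composing the map to $\PP^1$ with a variable rational function.

\subsection{Combs}
The following lemma is the comb construction of \cite{KMM} and \cite{GHS} over a varying nodal curve. See also \cite{BS} for vertical teeth over a relative curve. The ground field is algebraically closed.

\begin{lemma}\label{comb}
Let $T$ be a smooth variety with a closed point $0$, and let $\scc\to T$ be a flat projective family of curves with $\scc_0$ nodal. Let $\sw\to\scc$ be smooth, separated and of finite type, with SRC fibers over a dense open subset of $\scc_0$. Let $\sigma$ be a section over $\scc_0$. Then, after replacing $T$ by an \'etale neighborhood of $0$, there is a section of $\sw$ over an open subset of $\scc$ containing the generic points of $\scc_0$, which agrees with $\sigma$ at these points.
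\end{lemma}

\begin{proof}
Set $\se:=\sigma^*T_{\sw/\scc}$. A smooth point $c\in\scc_0$, a local parameter $t$ at $c$ and a vector $\xi\in\se(c)$ give a principal part $\xi/t$, hence a class in $H^1(\scc_0,\se)$. By Serre duality these classes span $H^1$ when $c$ ranges over a dense set. If $\sw_c$ is SRC, the tangent vectors $g'(0)$ of very free curves $g:\PP^1\to\sw_c$ with $g(0)=\sigma(c)$ are dense in $\se(c)$, by (S1). Choosing them one at a time, we find distinct points $c_1,\dots,c_m$ and such curves $g_j$ for which the classes of $g_j'(0)/t_j$ span $H^1(\scc_0,\se)$.

\'Etale locally on $T$, extend $c_j$ to a section of $\scc$ with local equation $t_j$. Let $\scc'\to T\times\A^m$ be the blow-up of $\scc\times\A^m$ along the loci $t_j=\delta_j=0$, where the $\delta_j$ are the coordinates of $\A^m$. Its central fiber $\scc'_0$ is $\scc_0$ with a line attached at each $c_j$, and the new nodes have equations $t_jt'_j=\delta_j$. The section $\sigma$ and the $g_j$ define a section over $\scc'_0$ of the pullback of $\sw$. Sections of this pullback form an algebraic space $H$, locally of finite type over $T\times\A^m$ \cite{Ol}.

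Since the $g_j$ are free, the obstruction space of $H\to T\times\A^m$ at our point is $H^1(\scc_0,\se)$. We compute the obstruction in the direction $\delta_j$. In \'etale coordinates on the fibers, centered at $\sigma(c_j)$, the section extends near the node as $\sigma(t_j)+g_j(t_j')$. Along $\scc_0$ and modulo $\delta_j^2$, this equals $\sigma(t_j)+\delta_jg'_j(0)/t_j$. So the obstruction is, up to sign, the class of $g_j'(0)/t_j$. As these classes span, every obstruction to lifting along a small extension can be cancelled by changing the lifts of the $\delta_j$. Thus $H\to T$ is smooth at our point. It has a section through this point \'etale locally, and we restrict the resulting section of $\sw$ to the complement of the exceptional locus.
\end{proof}

\subsection{Moving the map to the line}
Let $X$ be SRC over $F(x)$, and let $\sv\to\PP^1_F$ be a projective model of $X$. Let $\Delta_0\subset\PP^1(F)$ be a finite set outside which $\sv$ is smooth with SRC fibers; we assume that $\infty\notin\Delta_0$. We view a point $h=(a:b)$ of the projective space $\PP^{2e+1}$ of pairs of polynomials of degree $\le e$ as the rational function $a/b$.

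\begin{proposition}\label{deform}
Let $C$ be a smooth projective connected curve over an algebraically closed field $F_1\supset F$. Let $x:C\to\PP^1$ be finite and separable, and let $\gamma\in X(F_1(C))$ lie over the generic point of $X$. Then there is a nonzero $P\in F[x]$ with the following property. For $e\geq2$, set
$$W_e:=\{(a,b)\in F[x]^2:\ \deg a,\deg b\le e,\ \ P\mid a-xb\}.$$
There are $q\in F[x]$ of degree $e-1$, an \'etale map $Q_0\to\PP(W_e)_{F_1}$, a point $o\in Q_0(F_1)$ over $h_0:=(xq:q)$, and a rational map
$$G:Q_0\times C\dashrightarrow\sv$$
lifting $(h,c)\mapsto h(x(c))$, which is defined at the generic point of $o\times C$ and equals $\gamma$ there.
\end{proposition}

\begin{proof}
(i) {\em Charts at the bad points.} Set $\Delta:=x^{-1}(\Delta_0)\subset C$. A dense open subset of $\sv$ lying over $\A^1\setminus\Delta_0$ has the form $\{f=0,\ g\ne0\}$, with $f,g\in F[x,y_0,\dots,y_d]$ and $f_0:=\partial f/\partial y_0$ invertible on it. Let $\gamma_i\in F_1(C)$ be the coordinates of $\gamma$. For $c\in\Delta$ with local parameter $t$, substitute
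$$x'=x+t^{2N}\rho,\qquad y_0=\gamma_0+t^Nv_0,\qquad y_i=\gamma_i+t^{2N}v_i\quad(i\ge1).$$
For $N$ large, Taylor's formula gives
\begin{equation}\label{chart}
f(x',y)=t^Nf_0(x,\gamma)\,(v_0+tA),\qquad g(x',y)=g(x,\gamma)\,(1+tA'),
\end{equation}
with $A,A'\in\so_{C,c}[v,\rho]$ vanishing at $v=\rho=0$. Fix an $N$ that works for all $c\in\Delta$, and set $P:=\prod_{\beta\in\Delta_0}(x-\beta)^{2N}$.

\smallskip
(ii) {\em The family of curves.} Choose $q$ with simple roots, lying outside $\Delta_0$ and outside the branch locus of $x$. Let $T$ be a small neighborhood of $h_0$ in $\PP(W_e)_{F_1}$. Let $\scc\subset T\times C\times\PP^1$ be the divisor given by the homogenization of $x'b(x)=a(x)$, where $x'$ is the coordinate on the last factor. It is flat over $T$. Its fiber $\scc_0$ at $h_0$ is nodal: it is the union of the graph of $x$ and the lines $\{c_j\}\times\PP^1$, where the $c_j$ are the zeros of $q(x)$ on $C$.

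By (S2) there are sections $\sigma_j$ of $\sv_{F_1}\to\PP^1$ with $\sigma_j(x(c_j))=\gamma(c_j)$. N\'eron smoothening \cite[3.1]{BLR} gives a smooth separated $\sv'\to\PP^1_{F_1}$ to which all the $\sigma_j$ lift, with a map to $\sv_{F_1}$ that is an isomorphism outside $\Delta_0$.

\smallskip
(iii) {\em The smooth fibration.} Near $T\times\Delta$, the projection $\scc\to T\times C$ is an isomorphism and $x'-x=(a-xb)/b$. By the definition of $W_e$, this equals $t^{2N}\rho$ for a regular function $\rho$ vanishing on $\scc_0$. Over a neighborhood of $T\times\{c\}$, consider the smooth locus of $\{v_0+tA=0,\ 1+tA'\ne0\}$. It contains the whole fiber over $t=0$. By (\ref{chart}), over $t\neq0$ it is an open subscheme of $x'^*\sv'$.

We glue these charts to the restriction of $x'^*\sv'$ to $\scc\setminus(T\times\Delta)$, and obtain a smooth separated morphism $\sw\to\scc$. The point $\gamma$, given by $v=0$ in the charts, and the $\sigma_j$ define a section over $\scc_0$. Lemma \ref{comb} now yields $Q_0$ and $G$.
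\end{proof}

\subsection{Irreducibility of pullbacks}
Let $B\to\PP^1$ be a connected Galois covering of smooth projective curves over $\wt F$, with group $N$.

\begin{lemma}\label{bad}
For integers $e,m\geq1$, there is a closed subset $\sbb\subset\PP^{2e+1}_{\wt F}$ of dimension at most $(3e+m)/2+1$ with the following property. Let $\Omega\supset\wt F$ be algebraically closed and let $h\in\PP^{2e+1}(\Omega)\setminus\sbb$. Let $x:D\to\PP^1_\Omega$ be a finite map of smooth connected curves whose separable part has at most $m$ branch points. Then $h$ is nonconstant and the pullback of $B$ by $h\circ x$ is irreducible.
\end{lemma}

\begin{proof}
Write $h=(ga_1:gb_1)$, where $a_1,b_1$ are coprime binary forms of degree $e_1$ and $g$ is a binary form of degree $e-e_1$. We take for $\sbb$ the closure of the union of three loci.
\begin{enumerate}
\item The function $h$ is constant. This locus has dimension $e+1$.
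\item The function $h$ is nonconstant and lifts to $B/H$, for a subgroup $H\subset N$ of index $n\geq2$. Then $B/H\simeq\PP^1$, and the dimension is at most $(e-e_1)+(2e_1/n+1)\le e+1$.
\item For some branch point $\beta$ of $B$, the fiber of $a_1/b_1$ over $\beta$ has at most $m$ simple points. It then has at most $(e_1+m)/2$ points, and the dimension is at most $(e-e_1)+(e_1+m)/2+(e_1+1)\le(3e+m)/2+1$.
\end{enumerate}
Let $h\notin\sbb$. By (1) and (2), the covering $h^*B\to\PP^1$ is irreducible and Galois with group $N$. If its pullback to $D$ were reducible, the separable part of $D\to\PP^1$ would dominate $h^*(B/H)$ for some $H\ne N$. Since $\PP^1$ is simply connected, $B/H$ is ramified over some $\beta$. Then $h^*(B/H)$ is ramified over every simple point of $h^{-1}(\beta)$. By (3) there are more than $m$ such points, a contradiction.
\end{proof}

\section{Acyclicity of the primary locus}
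We can now prove Theorem \ref{acyclic}. Let $\Sigma$, $Y$, $\kappa'$ be as in Proposition \ref{skeleton}. By parts (3) and (4) of that proposition, it suffices to prove the following.

\begin{proposition}\label{boundary}
For every $i\ge 0$, the boundary map $\partial:H^i(Y)\to H^{i+1}(\Sigma,Y)$ is zero.
\end{proposition}

\begin{proof}
Take $F_1$, $C$, $\gamma$, $Z$ as in Proposition \ref{curve}. If $F$ has characteristic $p$, replacing $F(x)$ by $F(x^{1/p^n})$ changes none of the spaces involved. So we may assume that $x:C\to\PP^1$ is separable. After a change of coordinate in ${\rm PGL}_2(\so_F)$, we may also assume that $\infty\notin\Delta_0$.

\smallskip
(i) {\em Choice of constants.} For $z\in Z$, the field $\kappa_z$ is a function field in one variable over $\wt F_1$. Its genus is at most $g(C)$, and its degree over $\wt F_1(x)$ is at most $\deg x$. By the Riemann--Hurwitz formula, its separable part has at most $m:=2g(C)+2\deg x$ branch points. Let $P$ be as in Proposition \ref{deform}, set $r:=i+3$, and choose $e$ so large that
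\begin{equation}\label{large}
(3e+m)/2+1+r<2e+1-\deg P\le\dim\PP(W_e).
\end{equation}
Let $h_0$, $Q_0$, $o$, $G$ be given by Proposition \ref{deform}. Let $\sbb$ be given by Lemma \ref{bad}, for the covering $B$ with function field $\kappa'$.

\smallskip
(ii) {\em A projective family of sections.} Choose a basis $w_0,w_1,\dots$ of $W_e$ that is orthonormal for the Gauss norm, with $w_0$ representing $h_0$. Let $F_2$ be an algebraic closure of $F_1(s'_{jl})$, where the $s'_{jl}$ are variables. Let $\Pi\simeq\PP^r$ be the linear subspace of $\PP(W_e)_{F_2}$ with basis $w_0$ and $\sum_ls'_{jl}w_l$, $1\le j\le r$.

Take the component through $o$ of the preimage of $\Pi$ in $Q_0$, and compactify it over $\Pi$. Flatten the closure of the graph of $G$ over this compactification \cite{RG}, and normalize. The graph is then quasi-finite over the generic point of each fiber $\{y\}\times C$. So $G$ is defined at all these points, by Zariski's main theorem. After an alteration \cite{dJ1} we obtain a smooth projective connected $F_2$-variety $Q$ of dimension $r$, a surjection $f:Q\to\Pi$, and a rational map $G:Q\times C\dashrightarrow\sv$ defined at the generic point of every fiber. We also obtain a point $o\in Q(F_2)$ over $h_0$, at which $G$ restricts to $\gamma$. Let $F'$ and $\Lambda\subset\Pi_{F'}$ be as in Proposition \ref{lefschetz}.

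\smallskip
(iii) {\em The evaluation map.} Extend each $z\in Z$ to $F_1(C)(s',s)$ by the Gauss norm. Let $Z'$ be the family of all further extensions to $F'(C)$, and let $Z'_0\subset Z'$ be the preimage of $Y$. Applying (\ref{transfer}) twice, we see that
\begin{equation}\label{inj}
H^{i+1}(\Sigma,Y)\to H^{i+1}(Z',Z'_0)\quad\text{is injective.}
\end{equation}
For $z\in Z'$, let $Q_z^{\an}$ be the analytification of $Q_{F'}$ for the absolute value $|\cdot|_z$. Let $\sq$ be the space of pairs $(z,y')$, where $z\in Z'$ and $y'$ is a point of the analytification of $Q_{F'(C)}$ for $|\cdot|_z$, subject to the condition
$$\Big|\sum a_jx^j\Big|=\max|a_j|\quad\text{at $y'$, for local functions $a_j$ on $Q_{F'}$.}$$
We give $\sq$ the topology of pointwise convergence. It is compact, because $Q$ is projective and the condition is closed.

Let $y\in Q_z^{\an}$ be the image of $y'$. The condition says that $y'$ induces the Gauss norm on $\sh(y)(x)$. By Lemma \ref{tensor}, the map $y'\mapsto y$ is a bijection, hence a homeomorphism, from the fiber $\sq_z$ onto $Q_z^{\an}$. By the same lemma, the residue field of $\sh(y)(C)$ at $y'$ is the fraction field $\kappa_{y'}$ of $\wt{\sh(y)}\otimes_{\wt F_1}\kappa_z$; here $\kappa_z$ still denotes the residue field of $F_1(C)$.

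Each $y'$ lies over the generic point of a fiber of $Q\times C\to Q$. So $G$ induces a continuous map ${\rm ev}:\sq\to\sv^{\an}$. The point $o$ gives a section $Z'\to\sq$, whose composition with ${\rm ev}$ is $\gamma$.

\smallskip
(iv) {\em The good locus.} Let $\sq_0\subset\sq$ be the closed subset where $z\in Z_0'$ or $y\in(f^{-1}\Lambda)^{\an}$. We claim that ${\rm ev}(\sq_0)\subset X^{\kappa'}$.

Let $\wt h\in\PP^{2e+1}(\wt{\sh(y)})$ be the reduction of $f(y)$. If $\wt h$ is nonconstant, then ${\rm ev}(z,y')$ lies over the Gauss point of $\PP^1_F$, that is, in $X^{\an}$. It lies in $X^{\kappa'}$ as soon as $\kappa_{y'}\otimes_{\kappa}\kappa'$ is a field, where $\kappa$ is embedded by $x\mapsto\wt h(x)$. By Lemma \ref{bad}, both conditions hold if $\wt h\notin\sbb$.

Now $\wt h$ lies in the reduction of $\Pi$, which is a generic $r$-plane through $\wt h_0$ in the reduction of $\PP(W_e)$. By (\ref{large}), this plane meets $\sbb$ at most in $\wt h_0$. So only the case $\wt h=\wt h_0$ remains. It does not occur for $y\in(f^{-1}\Lambda)^{\an}$, since $|s_0|=1$. If it occurs with $z\in Z'_0$, then $\wt h(x)=x$, and $\kappa_z\otimes_\kappa\kappa'$ is a field by Proposition \ref{curve}(3). As $\wt F_1$ is algebraically closed, $\kappa_{y'}\otimes_\kappa\kappa'$ is a field too. This proves the claim.

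\smallskip
(v) {\em Conclusion.} The fiber of the pair $(\sq,\sq_0)$ over $z$ is $(Q_z^{\an},Q_z^{\an})$ if $z\in Z_0'$, and $(Q_z^{\an},(f^{-1}\Lambda)^{\an})$ otherwise. Since $K_0$ contains a local field, Proposition \ref{lefschetz} applies. Together with proper base change, it gives $H^{i+1}(\sq,\sq_0)=0$.

Let $\alpha\in H^i(Y)=H^i(X^{\kappa'})$. The class ${\rm ev}^*\alpha\in H^i(\sq_0)$ has zero boundary. Pulling back by the section $(Z',Z_0')\to(\sq,\sq_0)$, we find that the image of $\partial\alpha$ in $H^{i+1}(Z',Z_0')$ vanishes. By (\ref{inj}), $\partial\alpha=0$.
\end{proof}

\begin{corollary}\label{fixed}
Let $X_0$ be an SRC variety over $K_0(x)$, and let $X$ be its base change to $F(x)$. Every $\varphi\in\Aut(F/K_0)$ fixes a point of $X^{\pr}$.
\end{corollary}
\begin{proof}
The finite complex $Y$ is stable under $\varphi$ and has the rational cohomology of a point. So the Lefschetz number of $\varphi$ on $Y$ is $1$.
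\end{proof}

\section{Degenerations}
It remains to pass from $K_0(x)$ to the discrete valuation rings of Theorem \ref{main}.

\subsection{Rational function fields}
Let $E$ be a local field with residue field $\F_q$, and let $K_1:=E(y_1,\dots,y_n)$ carry the Gauss norm.

\begin{proposition}\label{rational}
An SRC variety $X_1$ over $K_1$ has a point in a valued extension $L/K_1$ such that $\wt K_1$ is separably closed in $\wt L$.
\end{proposition}

\begin{proof}
Equip $E(a_1,\dots,a_n,b_1,\dots,b_n)$ with the Gauss norm. Let $K_0$ be a complete extension of it with the same residue field and with value group $\R_{>0}$. Embed $K_1$ isometrically in $K_0(x)$ by $y_i\mapsto a_i+b_ix$. By Bertini's theorem, an irreducible finite covering of $\A^n_{\overline\F_q}$ stays irreducible over the geometric generic line. So $\overline\F_q\wt K_1$ is separably closed in $\wt F(x)$.

Choose $\varphi\in\Aut(F/K_0)$ inducing the Frobenius on $\overline\F_q\subset\wt F$. Corollary \ref{fixed} gives a primary point $v$ of $X_{1,F(x)}$ fixed by $\varphi$. Let $L\subset\sh(v)$ be the completed residue field of its image in $X_1^{\an}$. Then $\varphi$ acts on $\sh(v)$ and is trivial on $L$. Let $\alpha\in\wt L$ be separable algebraic over $\wt K_1$. Since $v$ is primary, $\alpha$ lies in $\wt F(x)$, hence in $\overline\F_q\wt K_1$. Being fixed by $\varphi$, it lies in $\wt K_1$.
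\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{main}]
The conclusion is equivalent to the existence of a point of $\sx_k$ with values in a field in which $k$ is separably closed. It is stable under extension of $k$, and it descends along extensions in which $k$ is separably closed. So we may assume that $R$ is complete and contains $\so_E$, that the two rings share a uniformizer, and that $k$ is perfect. Let $K$ be the fraction field of $R$.

\smallskip
(i) {\em Approximation.} Let $(t_i)$ be the Teichm\"uller lifts of a transcendence basis of $k/\F_q$. Let $K_\infty$ be the separable closure of $E(t_i^{1/p^\infty})$ in $K$. It is henselian and dense in $K$. The extension $K/K_\infty$ is separable: in characteristic $p$, a uniformizer of $E$ is a $p$-basis of both fields.

The scheme $\sx$ descends to a proper scheme over a finitely generated $\so_{K_\infty}$-algebra $A\subset R$. By (S1), we may assume that its fibers are SRC over a dense smooth open subset of $\Spec A\otimes K_\infty$. By the implicit function theorem, the inclusion $A\to R$ can be approximated by a homomorphism $A\to\so_{K_\infty}$ whose generic point lies in this open subset. A close enough approximation does not change the special fiber. So we may assume that $\sx$ is defined over $\so_{K_\infty}$.

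Then $\sx$ is defined over $\so_{K'}$, for a subfield $K'\subset K_\infty$ that is finite, separable and unramified over a field $K_1=E(y_1,\dots,y_n)$ with the Gauss norm. Here the $y_j$ are $p$-power roots of some of the $t_i$. It suffices to prove the theorem for $R=\so_{K'}$.

\smallskip
(ii) {\em Weil restriction.} Let $X_1$ be the Weil restriction of $\sx_{K'}$ to $K_1$. Geometrically it is a product of conjugates of $\sx_{K'}$, so it is SRC. Let $L$ be given by Proposition \ref{rational}. Then $\sx(L\otimes_{K_1}K')=X_1(L)\ne\emptyset$, so $\sx$ has a point in a valued compositum $L'$ of $L$ and $K'$. Since $K'/K_1$ is unramified, the residue field of $L'$ is $\wt L\otimes_{\wt K_1}\wt{K'}$, and $\wt{K'}$ is separably closed in it. By properness, our point specializes to a point of the special fiber with values in this field.
\end{proof}

\subsection{Applications}\label{appl}
\subsubsection{Regular bases.}
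\begin{corollary}
Let $S$ be an integral scheme that is either regular, noetherian and of characteristic $p$, or smooth over the ring of integers of a finite extension of $\Q_p$. Let $\sx\to S$ be proper with SRC generic fiber. Then, for every point $s\in S$ of characteristic $p$, the fiber $\sx_s$ contains a geometrically irreducible subvariety defined over $k(s)$.
\end{corollary}
\begin{proof}
We may assume that $s$ is not the generic point. The order of vanishing at $s$ is a discrete valuation. It satisfies (H), and its residue field is purely transcendental over $k(s)$. Apply Theorem \ref{main}.
\end{proof}

\subsubsection{Normal components.}
\begin{corollary}
In Theorem \ref{main}, assume that the reduced irreducible components of $\sx_k$ are normal. Then one of them is geometrically irreducible. If moreover $R$ is henselian, $k$ is perfect and pseudo algebraically closed, and $\sx$ is flat with reduced special fiber, then $\sx(R)\neq\emptyset$.
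\end{corollary}
\begin{proof}
We argue as in \cite{Ko2}. The geometric components of a normal variety are disjoint and conjugate. So a normal variety containing a geometrically irreducible subvariety is itself geometrically irreducible. Under the additional assumptions, this component has a $k$-point at which $\sx$ is smooth over $R$, and Hensel's lemma lifts it.
\end{proof}

\subsubsection{Complete intersections.}
Let $k$ be a perfect field of characteristic $p$. Let $f_1,\dots,f_m$ be forms over $k$ in $n+1$ variables, of positive degrees with sum at most $n$. They can be lifted to $W(k)$ so as to define a smooth complete intersection on the generic fiber. This is a Fano variety in characteristic $0$, hence SRC \cite[V.2]{Ko1}. By Theorem \ref{main}, the common zero locus of the $f_i$ in $\PP^n_k$ contains a geometrically irreducible subvariety. In particular, perfect pseudo algebraically closed fields of characteristic $p$ are $C_1$, as Ax conjectured.

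\end{document}
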